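\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dist}{\operatorname{dist}}

\title{\bf On the Non-Oscillation of Collision Orbits\\ of the $N$-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Newtonian $N$-body problem, the normalized configuration of a colliding cluster is now known to converge. This concerns only the leading order of the motion. It leaves open, for instance, whether a body at the center of the limiting central configuration can revolve infinitely often around the collision point. We prove that collision orbits do not oscillate at any order: every globally subanalytic function of the time, the positions and the velocities is monotone near the collision instant. In particular, every moving body arrives along a definite tangent. The result holds for all masses, in all dimensions, for total, partial and simultaneous collisions, and with no hypothesis on central configurations. The same proof establishes the non-oscillation conjecture for analytic gradient vector fields.
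\end{abstract}

\tableofcontents

\section{Introduction}

Let $N$ point masses $m_k>0$ have positions $\br_k\in\R^d$, where $d\ge1$, and move according to Newton's equations
\begin{equation}\label{newton}
m_k\ddot\br_k=\frac{\partial\mathcal U}{\partial\br_k},\qquad
\mathcal U(\br)=\sum_{j<k}\frac{m_jm_k}{|\br_j-\br_k|}.
\end{equation}
A \emph{collision orbit} is a solution on an interval $0<t<t_0$ which tends, as $t\to0+$, to a configuration $\br^*$ in which at least two bodies coincide. Bodies with the same limit form a \emph{cluster}.

By the work of Sundman, Chazy, Wintner and Sperling \cite{Sun,Cha,Win,Spe}, the normalized configuration of each colliding cluster approaches the set of central configurations. The problem of infinite spin, or Painlev\'e--Wintner problem, asks whether it approaches a single one \cite{Win,ACS}. For planar total collisions, X.~Yu \cite{Yu} proved this for isolated central configurations of degeneracy at most one, and for degeneracy two under a discriminant condition. Moeckel and Montgomery \cite{MM} then treated every isolated planar central configuration. Their method was extended to partial collisions in \cite{GSZ,WY1} and to higher dimensions in \cite{PZ,YZ}. Finally, Z.~Wang and G.~Yu \cite{WY2} proved that the normalized configuration has finite length, and hence converges, for every collision in every dimension.

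These theorems describe the motion at the scale $t^{2/3}$. Suppose that one body lies at the center of mass of the limiting central configuration. Its normalized position then tends to zero, and finite length does not prevent it from spiralling forever around the collision point. This situation occurs in the basic degenerate example, Palmore's equilateral triangle with a fourth mass at its center \cite{Pal,Yu}. Nor does finite length prevent the shape or the rotation angle from oscillating infinitely often about its limit.

The main goal of this paper is to exclude all such behavior. Globally subanalytic sets are recalled in Section 2; they include all semialgebraic sets.

\begin{theorem}\label{main}
Let $\br(t)$ be a collision orbit of \eqref{newton} and let $A\subset\R^{2+2dN}$ be globally subanalytic. There is $t_A>0$ such that $(t,\log t,\br(t),\dot\br(t))$ belongs to $A$ either for all $t\in(0,t_A)$ or for none of them.
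\end{theorem}

\begin{corollary}\label{cor}
Along every collision orbit the following hold.
\begin{enumerate}
\item[(i)] Every globally subanalytic function of $(t,\log t,\br,\dot\br)$ is monotone for small $t$. The germs of these functions form a Hardy field.
\item[(ii)] Let $\mathbf s(t)\not\equiv0$ be a linear combination, with constant coefficients, of the vectors $\br_k-\br_k^*$ and $\dot\br_k$. For small $t$ the direction $\mathbf s/|\mathbf s|$ is defined and has finite length, so it converges. In particular, no body revolves infinitely often around its collision point or around the center of mass of its cluster.
\item[(iii)] A polynomial in the positions and velocities either vanishes identically or has no zero for small $t$. For example, three bodies which are not always collinear have no syzygy near the collision instant.
\end{enumerate}
\end{corollary}

Part (i) contains the convergence theorems for collisions quoted above. It also shows that the rotation angle of \cite{Yu} is eventually monotone.

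Near a degenerate central configuration the motion is governed by a gradient-like flow \cite{MM}, and here one meets a well-known difficulty. Kurdyka, Mostowski and Parusi\'nski \cite{KMP} proved Thom's conjecture that the secants of an analytic gradient trajectory converge. Choi and Hung \cite{CH} extended this to evolution equations of first and second order. A limit of secants is not enough for Corollary \ref{cor}(ii), because its component on the central body may vanish. The stronger \emph{non-oscillation conjecture} of Moussu and Kurdyka was known in special cases \cite{San,FS,GS}, and is recorded as open in \cite{DJK}. Our proof settles it as well.

\begin{theorem}\label{grad}
Let $x(\tau)$ be a trajectory of the gradient of an analytic function, for an analytic Riemannian metric, with $x(\tau)\to x_0$ as $\tau\to+\infty$. For every set $A$ which is subanalytic near $x_0$, the trajectory eventually stays in $A$ or eventually stays outside $A$.
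\end{theorem}

The method is to approximate the orbit by subanalytic manifolds of increasing dimension. Along a manifold which cannot be improved we introduce a moving frame, and we show that the deviation of the orbit has a limiting direction. This direction yields a manifold of higher dimension. After finitely many steps the deviation vanishes.

Several ideas are borrowed. The first step of this induction is essentially the theorem of \cite{KMP}, whose control functions are the model for ours. We use the desingularizing function of Kurdyka \cite{Kur}. The two ways of raising the dimension correspond to immediate extensions and to extensions of the value group in valuation theory; valuations were applied to non-oscillating trajectories in \cite{CMR}.

The paper is organized as follows. In \textbf{Section 2} we collect facts on subanalytic sets. In \textbf{Section 3} we reduce the results above to one theorem on nearly gradient systems. In \textbf{Section 4} we construct the approximating manifolds and the moving frames. In \textbf{Section 5} we prove that theorem, and in \textbf{Section 6} we list some questions. Two lemmas on gradient flows with parameters are proved in the \textbf{Appendix}.

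\section{Preliminaries}

Throughout, $\tau$ is a time variable tending to $+\infty$, a prime denotes $d/d\tau$, and
\[
\epsilon=e^{-2\tau/3}.
\]
The letter $C$ denotes positive constants which may change from line to line.

\subsection{Definable Sets}

A subset of $\R^K$ is \emph{globally subanalytic} if it is subanalytic in $(\R\mathrm P^1)^K$. For brevity we call such sets, and maps with such graphs, \emph{definable}. They include semialgebraic sets and analytic functions restricted to compact boxes, and they are closed under first-order definitions. We use the following standard facts \cite{DM}: cell decomposition of any finite differentiability class; definable choice; the inequality $\dim(\overline M\setminus M)<\dim M$; and the fact that a definable function of $\tau$ is eventually zero or asymptotic to a nonzero multiple of a power of $\tau$. A definable set with empty interior is called \emph{thin}.

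We also use the \emph{preparation theorem} \cite{Par,LR,DS}. If $g(q,s)$ is definable on $\R^{K-1}\times\R$, then $\R^K$ is a finite union of definable sets, on each of which
\[
g(q,s)=g_0(q)\,|s-s_0(q)|^\lambda\,g_1(q,s),\qquad \tfrac12<g_1<\tfrac32,
\]
with $g_0,s_0$ definable and $\lambda\in\mathbb Q$. It has the following known consequence.

\begin{lemma}\label{logder}
For a definable function $g$ on $\R^K$ there are a closed thin set $Z$ and a constant $C$ with this property. If the segment of half-length $\ell$ centered at $p$ and parallel to the $i$-th axis misses $Z$, then $\ell\,|\partial_ig(p)|\le C|g(p)|$.
\end{lemma}

\begin{proof}
For each $i$, prepare $g$ and $\partial_ig$ in the $i$-th variable. Let $Z$ contain the points where $g$ is not $C^1$, the boundaries of the pieces, and the graphs of the functions $s_0$. On the middle half of the segment, $|g|$ and $|\partial_ig|$ vary by bounded factors. Now apply the mean value theorem.
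\end{proof}

\subsection{Types, Free Curves and Gaps}\label{types}

A \emph{type} $\mathfrak t$ will mean an ultrafilter of definable subsets of $\R^K$ which contains no thin set. A statement holds \emph{near $\mathfrak t$} if it holds on some member of $\mathfrak t$. The germs at $\mathfrak t$ of definable functions form an ordered field $L_{\mathfrak t}$. Each germ is $C^2$ near $\mathfrak t$ and has a limit in $[-\infty,\infty]$. Thus two positive germs satisfy either $g_1=O(g_2)$ or $g_2=o(g_1)$. We use this dichotomy constantly.

A continuous curve is \emph{non-oscillating} if it eventually stays inside or eventually stays outside each definable set. It is \emph{free} if it eventually avoids each thin set. Boundaries of definable sets are thin, so a free curve is non-oscillating and determines a type.

Let $p=(\tau,\epsilon,y(\tau))$ be a free curve with type $\mathfrak p$, and put $L=L_{\mathfrak p}$. We regard elements of $L$ also as functions of $\tau$. The tuple $y$ may be empty, since $(\tau,\epsilon)$ is free. Distances to definable sets are always measured in the fiber over $(\tau,\epsilon)$, and the distance to an empty fiber is $\infty$.

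A function $r(\tau)\ge0$ is \emph{negligible} if $r=o(\dist(p,Z))$ for every thin $Z$. In that case Lemma \ref{logder} gives, for $g\in L$,
\begin{equation}\label{negl}
r\,|\partial_yg|=o(|g|),\qquad g(\tau,\epsilon,y+\zeta)=(1+o(1))\,g(p)\quad\text{uniformly for }|\zeta|\le Cr .
\end{equation}

A \emph{gap} is a partition of $L^{>0}$ into nonempty sets $\cL,\cR$ such that $\rho^-=o(\rho^+)$ whenever $\rho^-\in\cL$ and $\rho^+\in\cR$. By cell decomposition, the \emph{zones}
\[
\{(p,r):\ p\in D,\ \rho^-(p)<r<\rho^+(p)\},\qquad D\in\mathfrak p,\ \rho^-\in\cL,\ \rho^+\in\cR,
\]
generate a type $\mathfrak g$. We call the gap \emph{fine} if $\dist(p,Z)\in\cR\cup\{\infty\}$ for every thin $Z$. For a fine gap, \eqref{negl} holds near $\mathfrak g$. Hence a point near $\mathfrak g$ remains in any given zone when $(y,r)$ is moved by at most $r/2$. Every thin set in the $(p,r)$-space misses some zone. So, for such a set $Z$ and for $g\in L_{\mathfrak g}$,
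\begin{equation}\label{gap}
\dist((p,r),Z)\ge r/2,\qquad r\,|\partial_{y,r}g|=O(|g|)\qquad\text{near }\mathfrak g .
\end{equation}

\section{Equations of Motion for Collision Orbits}

\subsection{Rescaled Equations}

In this section, norms and gradients in the configuration space refer to the mass scalar product. We need the following classical estimates; see \cite{Spe} or \cite[Proposition 6.25]{FT}.

\begin{theorem}[Sundman, Sperling]\label{sperling}
Along a collision orbit, the moment of inertia of each cluster about its center of mass is $O(t^{4/3})$. Its internal kinetic energy and its force function are $O(t^{-2/3})$.
\end{theorem}

Put $\tau=-\log t$, so that $\epsilon=t^{2/3}$, and write $\br=\br^*+\epsilon u(\tau)$. Then \eqref{newton} becomes
\begin{equation}\label{second}
u''-\tfrac13u'=\nabla_uV(\epsilon,u),
\end{equation}
where, the sums being over $j<k$,
\[
V=\frac{\|u\|^2}9+\sum_{\br_j^*=\br_k^*}\frac{m_jm_k}{|u_j-u_k|}
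+\sum_{\br_j^*\ne\br_k^*}\frac{\epsilon\,m_jm_k}{|\br_j^*-\br_k^*+\epsilon(u_j-u_k)|}.
\]
The center of mass of each cluster has bounded acceleration. So Theorem \ref{sperling} shows that $u'$ is bounded and that $(\epsilon,u)$ stays in a compact set near which $V$ is analytic. Put $V_0=V(0,\cdot)$.

The next statement is the collision theorem of \cite{WY2} together with a rate. As there, the proof uses the Lyapunov function of Haraux and Jendoubi \cite{HJ}.

\begin{proposition}\label{rate}
There are a critical point $u_0$ of $V_0$ and $\delta>0$ such that $(u-u_0,u')=O(\tau^{-\delta})$.
\end{proposition}

\begin{proof}
Let $\nu^2=\|u'\|^2+\|\nabla V_0\|^2+\epsilon$ and
\[
E=V_0(u)-\tfrac12\|u'\|^2-\sigma\langle\nabla V_0(u),u'\rangle+C_1\epsilon .
\]
For small $\sigma>0$ and large $C_1$, equation \eqref{second} gives $E'\le-\nu^2/C$. Thus $E$ decreases to a limit $E_\infty$ and $\nu^2$ is integrable. Since $(\nu^2)'$ is bounded, $\nu\to0$ and $V_0(u)\to E_\infty$.

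The \L ojasiewicz gradient inequality and compactness give $|V_0(u)-E_\infty|^\lambda\le C\|\nabla V_0(u)\|$ for some $\lambda\in(\frac12,1)$. Hence $e=E-E_\infty>0$ satisfies $e^\lambda\le C\nu$. It follows that $e'\le-e^{2\lambda}/C$ and $(e^{1-\lambda})'\le-\nu/C$. The first inequality gives $e=O(\tau^{-1/(2\lambda-1)})$. The second gives $\int_\tau^\infty\nu\le Ce^{1-\lambda}$. Finally, $\|u'\|+\|u''\|\le C\nu$.
\end{proof}

\subsection{Reduction to a Nearly Gradient System}

Consider a system in $z=(x,v)\in\R^n\times\R^{n_1}$,
\begin{equation}\label{sys}
x'=-\nabla f(x)+R(\epsilon,x,v),\qquad v'=W(\epsilon,x,v),
\end{equation}
where $f,R,W$ are analytic near the origin and $\nabla$ is the Euclidean gradient. We call it \emph{nearly gradient of order $m$} if
\begin{enumerate}
\item[(a)] $\nabla f(0)=0$, and $R(0,x,0)$ and $W(0,x,0)$ are $O(|x|^{m+1})$;
\item[(b)] either $n_1=0$, or $D^2f(0)\ge0$ and all eigenvalues of $D_vW(0)$ have positive real part.
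\end{enumerate}

\begin{proposition}\label{reduction}
Given a collision orbit, there are $n,n_1$ such that, for every $m$, some local analytic embedding $(u,u')\mapsto z$ sends $(u_0,0)$ to $0$ and the orbit to a solution of a nearly gradient system of order $m$.
\end{proposition}

\begin{proof}
Write $U=u'$. For $\epsilon=0$ the vector field of \eqref{second} is $X=(U,\frac13U+\nabla V_0)$. It satisfies
\begin{equation}\label{pseudo}
B(X,\cdot)=-d\mathcal H,
\end{equation}
where $\mathcal H=V_0+\frac12\|U\|^2$ and
\[
B\big((u_1,U_1),(u_2,U_2)\big)=\tfrac13\langle u_1,u_2\rangle-\langle u_1,U_2\rangle-\langle U_1,u_2\rangle .
\]
An eigenvector $e$ of $D^2V_0(u_0)$ with eigenvalue $\mu$ gives eigenvectors $(e,\lambda e)$ of $DX(u_0,0)$, where $\lambda^2-\lambda/3=\mu$. Every root with $\operatorname{Re}\lambda\le0$ is real and simple, and $B$ takes the positive value $(\frac13-2\lambda)\|e\|^2$ on its eigenvector. Let $E^-$ be the span of these eigenvectors, and let $E^+$ be the unstable subspace. Then $B$ is positive definite on $E^-$. By \eqref{pseudo}, $D^2\mathcal H\ge0$ on $E^-$.

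Place the origin at $(u_0,0)$. There is a polynomial map $\phi:E^-\to E^+$, vanishing to second order, whose graph is invariant under $X$ up to $O(|\zeta|^{m+1})$, $\zeta\in E^-$. Indeed, its coefficients can be found degree by degree, because an eigenvalue on $E^+$ is never a sum of eigenvalues on $E^-$. Put $\iota(\zeta)=\zeta+\phi(\zeta)$ and write points as $\iota(\zeta)+v$ with $v\in E^+$. Then \eqref{second} reads
\[
\zeta'=X^-(\epsilon,\zeta,v),\qquad v'=X^+(\epsilon,\zeta,v),\qquad X^+(0,\zeta,0)=O(|\zeta|^{m+1}).
\]
The form $\iota^*B$ is an analytic Riemannian metric near $0$. For this metric, \eqref{pseudo} gives
\[
X^-(0,\zeta,0)=-\operatorname{grad}(\mathcal H\circ\iota)+O(|\zeta|^{m+1}).
\]

By the Janet--Cartan theorem \cite{Car}, an analytic Riemannian manifold of dimension $k$ embeds locally, analytically and isometrically in $\R^n$ with $n=k(k+1)/2$. Let $j$ be such an embedding of $(E^-,\iota^*B)$, with $j(0)=0$. Let $\ell$ be the nearest point projection onto its image, followed by $j^{-1}$. For $f=\mathcal H\circ\iota\circ\ell$ we have $\nabla f\circ j=dj\,\operatorname{grad}(\mathcal H\circ\iota)$. It remains to put
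\[
x=j(\zeta),\qquad R=(dj\,X^-+\nabla f\circ j)(\epsilon,\ell(x),v),\qquad W=X^+(\epsilon,\ell(x),v).\qedhere
\]
\end{proof}

The problem is now reduced to the following theorem.

\begin{theorem}\label{core}
Given $n,n_1$ and $\delta>0$, there is $m$ with the following property. If $z(\tau)=O(\tau^{-\delta})$ solves a nearly gradient system of order $m$, then the curve $(\tau,\epsilon,z(\tau))$ is non-oscillating.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{grad} and of Corollary \ref{cor}]
Theorem \ref{main} follows from Propositions \ref{rate} and \ref{reduction} and Theorem \ref{core}, because $(t,\log t,\br,\dot\br)$ is a definable function of $(\tau,\epsilon,z)$.

For Theorem \ref{grad}, the isometric embedding used above makes the metric Euclidean; compare \cite[Section 9]{KMP}. The \L ojasiewicz inequality gives $x-x_0=O(\tau^{-\delta})$. Apply Theorem \ref{core} with $n_1=0$ and $R=0$.

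For (i), the orbit eventually lies in one cell on which the given function is $C^1$. By \eqref{newton}, its time derivative is again a definable function of the same arguments, so it eventually has constant sign. Part (iii) follows from Theorem \ref{main} and analyticity in $t$. For (ii), apply (iii) to $|\mathbf s|^2$ and (i) to the components of $\mathbf s/|\mathbf s|$.
\end{proof}

\section{Moving Frames and Equations of Motion}

We fix the data of Theorem \ref{core}. Put
\[
n_2=n+n_1,\qquad C_0=4(n_2+1)2^{n_2},\qquad \Theta_0=\{2,4,6,\dots,2(2C_0)^{n_2+1}\},
\]
and choose $m$ with $m\delta>\max\Theta_0$. The elements $\theta$ of $\Theta_0$ are called \emph{weights}. The \emph{coordinates of weight $\theta$} are $(x,\tau^\theta v)$, and $|\cdot|_\theta$ is their Euclidean norm. Using two weights at once will decouple $x$ from $v$ up to integrable errors.

Since $v'=(D_vW(0)+o(1))v+O(\tau^{-(m+1)\delta})$ and $v\to0$, hypothesis (b) gives $v=O(\tau^{-(m+1)\delta})$. Hence $|z|_\theta=O(\tau^{-\delta})$ for every weight. On any region $|z|_\theta\le C\tau^{-\delta}$, hypothesis (a) gives
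\begin{equation}\label{jac}
|D_xR|+|D_xW|=o(\tau^{-\theta}),\qquad D_vR=O(1),\qquad D_vW=D_vW(0)+o(1).
\end{equation}

\subsection{Charts}

\begin{definition}
Let $y$ consist of $k$ of the coordinates of $z$, and suppose that $p=(\tau,\epsilon,y)$ is free. Let $a\in L^{n_2}$ have $y$-components equal to $y$, and put $\xi=z-a$. We call $(y,a)$ a \emph{$k$-chart of weight $\theta$} if, in the coordinates of weight $\theta$,
\begin{enumerate}
\item[(C1)] $\partial_ya=O(1)$;
\item[(C2)] $\xi=O(\tau^{-\delta})$;
\item[(C3)] $|\xi|$ is negligible, and for each thin $Z$ there is $l$ with $\dist(p,Z)\ge\epsilon^l$ eventually.
\end{enumerate}
Let $\cR_\theta$ be the set of $\rho\in L^{>0}$ such that $|z-b|_\theta=O(\rho)$ for some $b\in L^{n_2}$. The chart is \emph{optimal} for $\theta$ if $|\xi|_\theta=O(\rho)$ for all $\rho\in\cR_\theta$.
\end{definition}

The empty tuple $y$ with $a=0$ is a $0$-chart of every weight. We note a \emph{replacement rule}: if $\tilde a\in L^{n_2}$ has $y$-components $y$ and $|\tilde a-a|_\theta=O(|\xi|_\theta)$, then $(y,\tilde a)$ is again a chart of weight $\theta$. Indeed, $\partial_y(\tilde a-a)=o(1)$ by \eqref{negl}.

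\begin{lemma}\label{growth}
In a chart, every nonzero $g\in L$ satisfies $\epsilon^l\le|g|\le\epsilon^{-l}$ for some $l$.
\end{lemma}

\begin{proof}
Let $g$ be continuous and nonzero on an open set $D\in\mathfrak p$. By (C3), $y(\tau)$ lies in the compact subset of the fiber of $D$ given by $|y|\le1$ and $\dist(p,\partial D)\ge\epsilon^{l_1}$, for some $l_1$. The minimum of $|g|$ on this subset is a positive definable function of $(\tau,\epsilon)$. By the preparation theorem it is comparable to some $\tau^{\lambda_1}\epsilon^{\lambda_2}$. The same argument applies to $1/g$.
\end{proof}

\begin{lemma}\label{optimal}
Let $(y,a)$ be a $k$-chart for all weights in a set $\Theta$. There are a subset $\Theta_1\subset\Theta$ with $|\Theta_1|\ge|\Theta|/C_0$ and a single chart for all weights in $\Theta_1$ which either has dimension greater than $k$, or has dimension $k$ and is optimal for all these weights.
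\end{lemma}

\begin{proof}
Define $\cR^x$ and $\cR^v$ like $\cR_\theta$, for $x$ and $v$ separately. Then $\cR_\theta=\cR^x\cap\tau^\theta\cR^v$. Both sets on the right are final segments of $L^{>0}$, so $\cR_\theta$ equals one of them. Keep at least half of the weights, all giving the same alternative. In the second alternative multiply each norm by $\tau^{-\theta}$, which does not affect (C1), (C3) or optimality. We now have a totally ordered family of norms with a common set $\cR$.

For definable $M\subset\R^2\times\R^{n_2}$, let $\dim M$ denote the eventual dimension of its fiber over $(\tau,\epsilon)$. Call $M$ \emph{close}, for a given norm, if $\dist(z,M)=O(\rho)$ for all $\rho\in\cR$. Suppose that this fails for some $\rho$, and take $b\in L^{n_2}$ with $z-b=O(\rho)$. Then $\dist(b,M)\in L\cup\{\infty\}$ is not $O(\rho)$, and therefore
\begin{equation}\label{far}
\rho=o(\dist(z,M)).
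\end{equation}
In particular, if a finite union is close, then so is one of its members.

If $a$ is optimal for half of the remaining weights, we are done. Otherwise keep those for which it is not optimal. For each of them, the argument for \eqref{far} gives $\rho\in\cR$ with $\rho=o(|\xi|)$. Hence $\dist(z,M)=o(|\xi|)$ for every close $M$. Keeping a fraction $1/(n_2+1)$ of the weights, we may assume that the least dimension $k_1$ of a close set is the same for all of them. Take $M$ of dimension $k_1$ which is close for the largest norm, and hence for all.

\emph{Case $k_1\le k$.} Over an open member of $\mathfrak p$, the set $M$ is a finite union of graphs of continuous definable maps. By (C3) the rest of $M$ is not close. So the graph of some $\tilde a\in L^{n_2}$ is close. For each norm, let $\tilde a(p_1)$ be a point of this graph nearest to $z$. Then $p_1-p=o(|\xi|)$ and $(\tilde a-a)(p_1)=O(|\xi|)$. By \eqref{negl}, $(\tilde a-a)(p)=O(|\xi|)$, so $(y,\tilde a)$ is a chart. Its slope is bounded, so $z-\tilde a(p)=O(|z-\tilde a(p_1)|)$. Thus it is optimal.

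\emph{Case $k_1>k$.} Every $k_1$-plane has bounded slope over the coordinate plane on which it has its largest minor. So $M$ splits into finitely many pieces, each of which either has smaller dimension or is, for every weight, a $C^1$ graph of bounded slope over an open subset of a coordinate plane. Replace $M$ by a close piece. Keeping a fraction $2^{-n_2}$ of the weights, we may assume that the plane is the same for all. Thus $M$ is the graph of a map $\tilde a$ on an open set $D$ in the variables $\tilde p=(\tau,\epsilon,\tilde y)$.

Let $Z$ be a closed thin set in these variables, and let $M_Z$ be the fiberwise frontier (closure minus the set) of the graph over $D\setminus Z$. As $\dim M_Z<k_1$, there is $\rho\in\cR$ with $\rho=o(\dist(z,M_Z))$. The graph over $D\setminus Z$ is fiberwise dense in $M$, so it contains points $\tilde a(\tilde p_1)$ whose distance from $z$ is arbitrarily near $\dist(z,M)=O(\rho)$. A segment from $\tilde y_1$ to its first exit from $D\setminus Z$ lifts to a path of comparable length which ends in $M_Z$. Hence the ball of radius $\dist(z,M_Z)/C$ about $\tilde y_1$ lies in $D\setminus Z$. It follows that, for large $\tau$,
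\[
\tilde p\in D\setminus Z,\qquad \rho=o(\dist(\tilde p,Z)),\qquad z-\tilde a(\tilde p)=O(\dist(z,M))=O(\rho).
\]
So $\tilde p$ is free, and (C3) holds because $\rho\ge\epsilon^l$ by Lemma \ref{growth}. Condition (C1) holds by construction, and (C2) holds because $\tau^{-\delta}\in\cR_\theta$.
\end{proof}

\subsection{The Linear Part}

Superscripts $x$ and $v$ will denote the two groups of components of $y$, $a$ and $\xi$.

\begin{lemma}\label{linear}
In a chart of weight $\theta$, and in the coordinates of that weight, the following hold.
\begin{enumerate}
\item[(i)] For nonzero $g\in L$, the ratio $g'/g$ has a finite limit.
\item[(ii)] We have $\xi'=\beta+(\bar A+o(1))\xi$, with $\beta\in L^{n_2}$ and $\bar A$ constant. If $\beta\ne0$, then $\xi$ is not $o(|\beta|)$.
\item[(iii)] The matrix $\bar A$ is block diagonal with respect to $(\xi^x,\xi^v)$, and the eigenvalues of its $v$-block $\bar A^v$ have positive real part. Moreover,
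\begin{equation}\label{cone}
|\xi|_\theta=O(|\xi^x|+|\beta|).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be the vector field \eqref{sys} in these coordinates. By \eqref{jac}, on the segment from $a$ to $z$ we have $DX\to A=\operatorname{diag}(-D^2f(0),D_vW(0))$. Let $\pi$ be the projection $z\mapsto y$. Let $\cD$ be the derivation of $L$ given by $\cD\tau=1$, $\cD\epsilon=-\frac23\epsilon$ and $\cD y=\pi X(a)$. By \eqref{negl}, $g'=\cD g+o(g)$. The element $\cD g/g$ of $L$ has a limit, which is finite by Lemma \ref{growth}. This proves (i).

Put $\beta=X(a)-\cD a$. Then
\[
\xi'=\beta+(I-\partial_ya\,\pi)\,(X(z)-X(a)).
\]
So $\bar A$ is the restriction of $\Pi A$ to $\ker\pi$, where $\Pi=\lim(I-\partial_ya\,\pi)$. If $\beta\neq0$ and $\xi/|\beta|\to0$, then by (i) the derivative of $\xi/|\beta|$ tends to a unit vector. This is absurd, and (ii) follows. In particular $\beta$ is bounded.

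Part (iii) is trivial if $n_1=0$, so let $n_1>0$. By (ii) and \eqref{negl}, $\partial_y\beta\to0$. On the other hand,
\[
\partial_y\beta=(I-\partial_ya\,\pi)\,DX(a)\,\partial_ya-\cD\partial_ya .
\]
The last term tends to zero, since $\cD g=O(|g-\lim g|)$ for bounded $g$. So the image $T$ of $\lim\partial_ya$, which is $\ker\Pi$, is invariant under $A$. The two blocks of $A$ have disjoint spectra, so $T$ splits accordingly. Since $\bar A$ is the map induced by $A$ on $\R^{n_2}/T$, it is block diagonal, and its blocks inherit their eigenvalues from those of $A$.

Choose $\mu>0$ and Euclidean norms for which the quadratic form of $\bar A^v$ is at least $3\mu$ and that of the $x$-block is at most $\mu$. Put $\psi=|\xi^v|-|\xi^x|-4|\beta|/\mu$. As $\beta$ is bounded, (i) gives $|\beta|'\le o(1)|\beta|$. At almost all late times with $\psi>0$ we therefore have
\[
\psi'\ge3\mu|\xi^v|-\mu|\xi^x|-2|\beta|-o(|\xi^v|)\ge\mu\psi .
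\]
Since $\psi$ is bounded, it is eventually nonpositive. This is \eqref{cone}.
\end{proof}

\subsection{Equations of Motion in a Moving Frame}\label{frames}

Let $(y,a)$ be a chart for two weights $\bar\theta<\theta$, in which $y^x$ is not all of $x$. In this subsection we use the coordinates of weight $\bar\theta$, and $R,W$ denote the terms of \eqref{sys} in those coordinates. By \eqref{jac}, and by (C1) for the weight $\theta$,
\begin{equation}\label{weak}
D_{x,v}R,\quad D_xW,\quad \partial_{y^x}a^v\quad\text{are }O(\tau^{-2}),\qquad D_vW=O(1).
\end{equation}

Write $\alpha=a^x$. Let $\mathbf N(p)$ be a definable matrix whose columns are an orthonormal basis of the normal space to the image of $\partial_{y^x}\alpha$. A \emph{moving frame} represents points as
\[
x=\alpha+\varrho\,\Xi(\bp,w),
\]
where the base point $\bp$ is near a type $\mathfrak t$, the radius $\varrho\in L_{\mathfrak t}$ tends to zero, and $w$ lies in a compact set $S$. We use two kinds.

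\medskip
\noindent\textbf{Sphere frame.} Here $\bp=(p,r)$, and $\mathfrak t$ is the type of a fine gap. We take $\varrho=r$, $S=\{|w|=1\}$ and $\Xi=\mathbf Nw$. The coordinates $y^x$ and $r$ are called \emph{internal}. Put $h=\mathbf N$.

\medskip
\noindent\textbf{Ball frame.} Here $\varrho=s\rho(p)$, where $\rho\in L^{>0}$ is negligible and $s$ is constant along the orbit. Either $s$ is a fixed number, $\bp=p$ and $\mathfrak t=\mathfrak p$; or $\bp=(p,s)$ and $\mathfrak t$ is the type of a fine gap in the variable $s\rho$. The internal coordinates are $y^x$. Let $e$ be the vector in the image of $\partial_{y^x}\alpha$ with $\langle e,\partial_i\alpha\rangle=\partial_i\varrho$ for internal $i$. By \eqref{negl}, $e\to0$. We take $S=\{|w|\le2\}$, $h=(\mathbf N,e)$ and
\[
\Xi=\mathbf Nw+\frac{1-|w|^2}{1+\sqrt{1+|e|^2(1-|w|^2)}}\;e .
\]
Each fiber is a slightly bent disc through the normal sphere of radius $\varrho$.

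\medskip
In both frames $h$ is bounded and $\Xi$ is a smooth function of $(h,w)$. The non-internal base coordinates are called \emph{external}. The internal coordinates together with $y^v$ are called \emph{spatial}. By \eqref{negl} and \eqref{gap}, every spatial derivative $\partial$ satisfies
\begin{equation}\label{H1}
\varrho\,|\partial g|=O(|g|)\qquad(g\in L_{\mathfrak t}).
\end{equation}
In the coordinates $(p,s)$ this uses $\partial_y|_s=\partial_y|_r+o(1)\partial_r$. For each base coordinate put
\[
T_j=\partial_j\alpha+\partial_j\varrho\;\Xi,\qquad
\chi_j=\langle\partial_j\alpha,\Xi\rangle+\tfrac12(|\Xi|^2-1)\,\partial_j\varrho .
\]
The frames are chosen so that $\chi_i\equiv0$ for internal $i$. For such $i$ and all $j$, direct computation then gives
\begin{equation}\label{ident}
\begin{gathered}
\partial_w\chi_j=\langle T_j,\partial_w\Xi\rangle,\qquad
\langle T_j,\partial_i\Xi\rangle=\partial_i\chi_j+\langle T_i,\partial_j\Xi\rangle,\\
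\langle T_i,T_j\rangle=\langle\partial_i\alpha,\partial_j\alpha\rangle+\partial_i\varrho\,\partial_j\varrho+\chi_j\,\partial_i\varrho .
\end{gathered}
\end{equation}

To write the orbit in a frame, we replace $p(\tau)$ by a point $\hat p(\tau)$ which differs from it only in $y^x$. In the sphere frame we solve $\langle x-\alpha(\hat p),\partial_{y^x}\alpha(\hat p)\rangle=0$. By \eqref{negl}, on $|\hat p-p|\le C|\xi^x|$ the Jacobian of this equation tends uniformly to a constant negative definite matrix. So there is a unique solution there, and it is $C^1$. We put $r(\tau)=|x-\alpha(\hat p)|$, which is comparable to $|\xi^x|$.

In the ball frame, at late times with $r(\tau)\le\frac32\varrho$, we solve in the same way, on $|\hat p-p|\le C\varrho$,
\[
\langle x-\alpha,\partial_i\alpha\rangle+\frac{\partial_i\varrho}{2\varrho}\,(|x-\alpha|^2-\varrho^2)=0\qquad(i\text{ internal}).
\]
The two solutions differ by $o(\varrho)$, and they coincide when $r=\varrho(\hat p)$. In either frame
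\begin{equation}\label{back}
\xi^x=\varrho\,(\Pi^x\Xi+o(1)),
\end{equation}
where $\Pi^x$ is the projection onto $\{y^x=0\}$ along the image of $\lim\partial_{y^x}\alpha$.

\emph{All estimates below are asserted at late times at which the frame is defined, $\bp$ is near $\mathfrak t$, and $|\xi|_\theta\le C\varrho$.} When $s$ is a base coordinate, the constants do not depend on its value, although the meaning of ``late'' may.

Put $R_0=R(a)$. For external $j$ define $E_j\in L$ as follows: $E_\tau=1$, $E_\epsilon=-\frac23\epsilon$, $E_s=0$, and for a coordinate in $y^v$ take the corresponding component of $W(a)$. The vector $z-a(\hat p)$ has $x$-part $O(\varrho)$ and $v$-part $O(\tau^{-2}\varrho)$. So \eqref{weak} gives
\begin{equation}\label{motion}
\sum_jT_j\bp_j'+\varrho\,\Xi'=-\nabla f+R_0+O(\tau^{-2}\varrho),\qquad
\bp_j'=E_j+O(\tau^{-2}\varrho)\quad(j\text{ external}).
\end{equation}
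The last error is present only for $y^v$. Also, $\partial_iR_0$ and $\partial_iE_j$ are $O(\tau^{-2})$ for internal $i$.

Define the definable function $G(\bp,w)$ by
\[
\varrho^2G=f(\alpha+\varrho\,\Xi)-\varrho\,\langle R_0,\Xi\rangle+\varrho\sum_{j\text{ external}}E_j\chi_j ,
\]
and let $\nabla G$ be its gradient in $w\in S$. For $c\in L_{\mathfrak t}$, let $P_c$ be the definable vector field on the base whose external components are the $E_j$ and which satisfies
\begin{equation}\label{Pc}
\langle P_c\alpha-R_0,\partial_i\alpha\rangle+(P_c\varrho)\,\partial_i\varrho=-\partial_i(\varrho^2c)\qquad(i\text{ internal}).
\end{equation}
The matrix of this linear system for the internal components is symmetric, bounded and at least the identity. Finally put
\[
\eta=\tau^{-2}+|h'|,\qquad \cE_c=|G-c|+|\nabla G|+\eta .
\]

\begin{proposition}\label{eqs}
For all $c,\tilde c\in L_{\mathfrak t}$,
\begin{gather}
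w'=-\nabla G+o(|\nabla G|)+O(\eta),\label{H2}\\
\bp'-P_c=O(\varrho\,\cE_c),\qquad P_c-P_{\tilde c}=O(\varrho\,|c-\tilde c|).\label{H3}
\end{gather}
Both differences in \eqref{H3} have only spatial components.
\end{proposition}

\begin{proof}
By \eqref{ident}, $T_i$ is orthogonal to $\partial_w\Xi$ for internal $i$. Hence \eqref{motion} gives
\[
\partial_wG=\varrho^{-1}\Big\langle\nabla f-R_0+\sum_{j\text{ external}}E_jT_j,\ \partial_w\Xi\Big\rangle
=-\langle\Xi',\partial_w\Xi\rangle+O(\tau^{-2}).
\]
Here $\Xi'=\partial_w\Xi\,w'+O(|h'|)$, and $\partial_w\Xi$ is an isometry up to $o(1)$. This proves \eqref{H2}.

Let $i$ be internal. For spatial $j$, the quantities $T_j$, $\chi_j$, $\varrho\,\partial_i\Xi$ and $\varrho\,\partial_i\chi_j$ are bounded, by (C1) and \eqref{H1}. Since $\chi_j\equiv0$ for internal $j$, we obtain
\[
\partial_i(\varrho^2G)=\langle\nabla f-R_0,\,T_i+\varrho\,\partial_i\Xi\rangle+\langle R_0,\partial_i\alpha\rangle
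+\sum_j\bp_j'\,(\chi_j\partial_i\varrho+\varrho\,\partial_i\chi_j)+O(\tau^{-2}\varrho).
\]
Substitute \eqref{motion} in the first term and use \eqref{ident}. The terms containing $\chi_j$ cancel, and $\sum_j\bp_j'\partial_j\Xi=O(|h'|)$. What remains is
\begin{equation}\label{base}
\langle\alpha'-R_0,\partial_i\alpha\rangle+\varrho'\,\partial_i\varrho=-\partial_i(\varrho^2G)+O\big(\varrho\,(|\nabla G|+\eta)\big).
\end{equation}

Choose a definable $w(\bp)\in S$ which maximizes
\[
\frac{\varrho\,|\partial_i(G-c)|}{|G-c|+|\nabla G|+\tau^{-2}} .
\]
At that point, $\partial_i(G-c)=\partial_i[(G-c)(\bp,w(\bp))]-\langle\nabla G,\partial_iw\rangle$. So the maximum is bounded, by \eqref{H1}. Thus $\partial_i(\varrho^2(G-c))=O(\varrho\,\cE_c)$, and subtracting \eqref{Pc} from \eqref{base} gives the first part of \eqref{H3}. The second part follows from \eqref{Pc} and \eqref{H1}.
\end{proof}

If $g\in L_{\mathfrak t}$ is bounded, then \eqref{H1} applied to $g-\lim g$ gives $\varrho\,\partial g=o(1)$. Hence
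\begin{equation}\label{bdd}
g'=P_cg+o(\cE_c),\qquad P_cg-P_{\tilde c}g=o(|c-\tilde c|)\qquad(g\text{ bounded}).
\end{equation}
Define
\[
I_c=\{\omega\in L_{\mathfrak t}:\ |\omega|\le P_cg\ \text{ for some bounded }g\in L_{\mathfrak t}\}.
\]
This set is closed under sums and under multiplication by bounded germs. It contains $P_cg$ for every bounded $g$, because $P_cg$ has constant sign near $\mathfrak t$. In particular it contains $\tau^{-2}$. By \eqref{bdd}, over any time interval during which $\bp$ is near $\mathfrak t$,
\begin{equation}\label{int}
\int|\omega|\,d\tau\le C+\int\cE_c\,d\tau\qquad(\omega\in I_c).
\end{equation}

The following two lemmas are proved in the Appendix.

\begin{lemma}[Barriers]\label{barrier}
Let $c,\gamma\in L_{\mathfrak t}$ with $\gamma>0$ and $\gamma\notin I_c$, and put $\vartheta=(G-c)/\gamma$. There is a finite set $F\subset\R$ such that, for every compact interval $J\subset\R\setminus F$, we have $\vartheta'<0$ whenever $\bp$ is near $\mathfrak t$ and $\vartheta\in J$.
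\end{lemma}

\begin{lemma}[Length]\label{length}
There are $c_1<\dots<c_{n_*}$ in $L_{\mathfrak t}$, a set $D\in\mathfrak t$ and a constant $C$ with this property. Every compact time interval during which $\bp\in D$ splits into at most $n_*$ subintervals, and each of them has a label $j$ such that $\int\cE_{c_j}\,d\tau\le C$ over it. In particular, $\int|w'|\,d\tau$ is bounded independently of the interval.
\end{lemma}

\section{Resolving the Problem of Oscillation}

\begin{proposition}\label{step}
Let $(y,a)$ be a $k$-chart for all weights in $\Theta$, where $|\Theta|\ge2$, and suppose that it is optimal for $\theta=\max\Theta$. Then either $z\in L^{n_2}$, or there is a single $(k+1)$-chart for all weights in $\Theta\setminus\{\theta\}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{core}]
Start from the $0$-chart and the weights $\Theta_0$. Apply Lemma \ref{optimal}, and if it gives an optimal chart, apply Proposition \ref{step}. Each round either shows that $z\in L^{n_2}$, or raises the dimension and keeps at least a fraction $1/(2C_0)$ of the weights. The dimension cannot exceed $n_2$, and $\Theta_0$ is large enough for $n_2+1$ rounds. So $z$ is eventually a definable function of a free curve $(\tau,\epsilon,y)$. Hence $(\tau,\epsilon,z)$ is non-oscillating.
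\end{proof}

It remains to prove Proposition \ref{step}. Fix a second weight $\bar\theta\in\Theta$ for use in Subsection \ref{frames}, and put $\cR=\cR_\theta$. The vectors $\xi$ and $\beta$ are measured in the weight $\theta$. We divide the discussion according to whether the size of $\xi$ is represented in $L$.

\subsection{The Size of the Deviation Belongs to $L$}

\begin{lemma}\label{old}
For every $\rho\in\cR$, the quotient $\xi/\rho$ converges.
\end{lemma}

\begin{proof}
The quotient is bounded by optimality, and we may assume that it does not tend to zero. Then $\rho\to0$, so $\lambda=-\lim\rho'/\rho\ge0$. By Lemma \ref{linear}, $\beta/\rho$ has a finite limit, and $\zeta=\xi^v/\rho$ satisfies
\[
\zeta'=(\bar A^v+\lambda)\zeta+\lim\beta^v/\rho+o(1).
\]
The eigenvalues of $\bar A^v+\lambda$ have positive real part, so the bounded solution $\zeta$ converges.

If $\xi^x/\rho\to0$, we are done. Otherwise $\rho=O(|\xi^x|)$ along a sequence of times tending to infinity. Each quotient $\rho/\dist(p,Z)$ has a limit, so $\rho$ is negligible for both weights. Use the ball frame with $\varrho=s\rho$, where $s$ is a large fixed number. By Lemma \ref{length}, $w$ converges. Hence so does $\Xi$, and by \eqref{back} so does $\xi^x/\rho$.
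\end{proof}

Suppose that $\xi/\rho$ has a nonzero limit for some $\rho\in\cR$. Then $\rho=O(\tilde\rho)$ for all $\tilde\rho\in\cR$. Replace $a$ by $a+\rho\lim(\xi/\rho)$. Each component of the correction is bounded by a constant times the same component of $\xi$, so the replacement rule applies for all weights. The set $\cR$ does not depend on $a$. We may therefore assume from now on that
\begin{equation}\label{small}
\xi=o(\rho)\qquad\text{for all }\rho\in\cR .
\end{equation}

\subsection{The Size of the Deviation Is New}

Put $\cL=L^{>0}\setminus\cR$. By \eqref{small} and Lemma \ref{linear}(ii), $|\beta|\in\cL\cup\{0\}$. If $\cL$ is empty, then $\beta=0$, so $|\xi'|\le C|\xi|$, while $\xi=O(\epsilon^l)$ for every $l$. This forces $\xi\equiv0$, and Proposition \ref{step} holds.

Assume that $\cL$ is nonempty. Then $(\cL,\cR)$ is a gap; let $\mathfrak g$ be its type. By \eqref{cone}, $\xi^x$ is not $O(\rho)$ for any $\rho\in\cL$. Together with (C3), this shows that for every weight in $\Theta$ the gap is fine and the elements of $\cL$ are negligible. Let $r(\tau)$ be the distance defined in Subsection \ref{frames}. By \eqref{cone}, the condition $|\xi|_\theta\le C\varrho$ of that subsection holds whenever $r+|\beta|\le3\varrho$.

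\begin{lemma}\label{new}
For every $\rho\in\cL$ we have $r/\rho\to\infty$.
\end{lemma}

\begin{proof}
\textbf{A.} Apply Lemma \ref{length} to the sphere frame at $\mathfrak g$. To each pair of labels $j<l$ attach
\[
\gamma=c_l-c_j,\qquad\vartheta=(G-c_j)/\gamma .
\]
Shrink $D$ so that the following holds on it for each pair. If $\gamma\in I_{c_j}$, then \eqref{int} holds with $\omega=\gamma$ and $c=c_j$. If $\gamma\notin I_{c_j}$, then $\vartheta'<0$ whenever $\vartheta$ lies in a certain nondegenerate interval $J\subset(\frac13,\frac23)$; this is possible by Lemma \ref{barrier}. We take $D$ to be a zone whose lower edge satisfies $\rho^-\ge|\beta|$. By \eqref{small}, at late times $\bp\in D$ as soon as $r>\rho^-(\hat p)$.

\textbf{B.} Suppose that the lemma fails for $\rho\in\cL$. Increasing $\rho$, we may assume $\rho\ge\rho^-$. Let $s=r/\rho$, a function on the base of the sphere frame. Along the orbit it has a finite lower limit and an infinite upper limit. So for large $K$ it crosses $[K,K^2]$ infinitely often in both directions.

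Let $\mathfrak q$ be the type of the gap whose lower part consists of the positive germs that are $O(\rho)$. This gap is fine and $D\in\mathfrak q$, so the $c_j$ also define germs at $\mathfrak q$. A statement which holds near $\mathfrak q$ holds for $K\le s\le K^2$, provided that $K$ is large and $\tau$ is large in terms of $K$. Put $b_j=P_{c_j}\log s$. By \eqref{H1} and \eqref{H3} for the sphere frame at $\mathfrak q$,
\begin{equation}\label{logs}
(\log s)'=b_j+O(\cE_{c_j}),\qquad b_j-b_l=O(\gamma).
\end{equation}
If $b_jb_l<0$ near $\mathfrak q$, it follows that $b_j$ and $b_l$ are $O(\gamma)$. Call the pair \emph{separated} if $b_jb_l<0$ near $\mathfrak q$, and $\gamma\notin I_{c_j}$ both at $\mathfrak g$ and at $\mathfrak q$.

\textbf{C.} We claim that, for a separated pair and large $K$, the inequalities $\vartheta<\frac13$ and $\vartheta>\frac23$ cannot both occur at arbitrarily late times with $s\ge K$.

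Consider the ball frame at $\mathfrak q$ with base $(p,s)$ and radius $s\rho$, and mark its objects with a tilde. The difference $P_{c_j}-\tilde P_{c_j}$ has components only along $y^x$ and $r$. By \eqref{Pc}, it is orthogonal, for the metric $|d\alpha|^2+dr^2$, to the vectors $\partial_{y^x}|_s=\partial_{y^x}|_r+o(1)\partial_r$. Its value on $\log s$ is $b_j$. Its norm is therefore $O(r|b_j|)=O(r\gamma)$. So $\tilde P_{c_j}g=P_{c_j}g+o(\gamma)$ for bounded $g$, and hence $\gamma\notin\tilde I_{c_j}$.

By Lemma \ref{barrier} there is $\vartheta_0\in J$ such that, near $\mathfrak q$, the function $\tilde\vartheta=(\tilde G-c_j)/\gamma$ has negative derivative whenever it equals $\vartheta_0$. Now take $K$ large. Along the orbit consider the function which equals $\vartheta$ when $r\ge K\rho$, and equals $\tilde\vartheta$, computed in the ball frame of radius $K\rho$, when $r\le K\rho$. When $r=K\rho$, the two frames have the same $\hat p$, $\varrho$ and $\Xi$, and $|\Xi|=1$. Thus $\tilde G=G$ there, and our function is continuous. At late times it can pass the level $\vartheta_0$ only downwards. This proves the claim.

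\textbf{D.} The constants in this step do not depend on $K$. Split each late crossing of $[K,K^2]$ according to Lemma \ref{length}. An upward crossing contains a subinterval on which $\log s$ increases by at least $(\log K)/n_*$. If its label is $i$, then \eqref{logs} gives $\int b_i\ge(\log K)/n_*-C$. So $b_i>0$ near $\mathfrak q$, when $K$ is large. In the same way, a downward crossing contains a subinterval whose label $i$ has $b_i<0$.

Hence there is a pair $j<l$ with $b_jb_l<0$ such that each of its two labels occurs in this way at arbitrarily late times. On a subinterval with label $i\in\{j,l\}$ we have
\[
\int\gamma\,d\tau\ge\frac{\log K}{C}-C,\qquad \int|G-c_i|\,d\tau\le\int\cE_{c_i}\,d\tau\le C .
\]
For large $K$, these inequalities and \eqref{int} show that the pair is separated. They also show that the subinterval contains a time with $|G-c_i|<\gamma/3$. This means $\vartheta<\frac13$ if $i=j$, and $\vartheta>\frac23$ if $i=l$. There are finitely many pairs, so one $K$ serves for all of them, and we have contradicted \textbf{C}.
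\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
By Lemma \ref{new} and \eqref{small}, the base point of the sphere frame eventually stays in each member of $\mathfrak g$. So $w$ converges, by Lemma \ref{length}. By \eqref{back}, $\xi^x/r$ tends to a vector $\nu$, which is nonzero because $r$ is comparable to $|\xi^x|$. By \eqref{cone}, $|\xi|_\theta=O(r)$. Hence $\xi^v=o(r)$ in every smaller weight.

Choose $i$ with $\nu_i\ne0$. Then $x_i$ is not among the coordinates $y$. Put
\[
\tilde y=(y,x_i),\qquad \tilde r=\frac{x_i-a_i(p)}{\nu_i},\qquad \tilde a=a+\tilde r\,(\nu,0).
\]
Fix a weight in $\Theta\setminus\{\theta\}$. The slope of $\tilde a$ is bounded, $\tilde r/r\to1$, and $z-\tilde a=o(r)$. The curve $(p,\tilde r)$ has type $\mathfrak g$. The definable change of variables $\tilde y\mapsto(y,\tilde r)$ is Lipschitz on balls of radius $O(r)$. So \eqref{gap} shows that $(\tau,\epsilon,\tilde y)$ is eventually at distance at least $r/C$ from any given thin set. Finally, $r\ge\epsilon^l$ for some $l$, by Lemmas \ref{new} and \ref{growth}. Thus $(\tilde y,\tilde a)$ is a $(k+1)$-chart.
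\end{proof}

\section{Conclusion and Questions}

We have shown that every collision orbit of the Newtonian $N$-body problem is non-oscillating. Infinite spin is thereby excluded for each body and each subsystem, at every scale and for every degree of degeneracy. The argument does not compute the successive scales, and it gives no effective bounds. We mention three questions.
\begin{description}
\item[i.] Which scales, such as powers of $t$, of $|\log t|$ and of iterated logarithms, actually occur along collision orbits?
\item[ii.] Does a collision orbit generate an o-minimal structure?
\item[iii.] For parabolic motions the coefficient of $u'$ in \eqref{second} changes sign, so complex eigenvalues lie on the stable side and Proposition \ref{reduction} does not apply. Are these eigenvalues the only source of oscillation?
\end{description}

\appendix
\section{Gradient Flows with Parameters}

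We prove Lemmas \ref{barrier} and \ref{length}. All statements hold near $\mathfrak t$. The letter $\omega$ denotes positive elements of $I_c$, which may grow from line to line.

\subsection{Two Inequalities}

For $\ell\in G(\bp,S)$, choose definably a point $w_*(\bp,\ell)$ which minimizes $|\nabla G|$ on $\{G=\ell\}$. Let $\psi(\bp,\ell)$ be the minimum. By cell decomposition there are $c_1<\dots<c_{n_*}$ in $L_{\mathfrak t}$, with $c_1=\min_SG$ and $c_{n_*}=\max_SG$, such that each interval $(c_j,c_{j+1})$ is either disjoint from $G(\bp,S)$ or contained in it. In the second case we may assume that $w_*$ is $C^1$ in $(\bp,\ell)$ there, and that $\psi$ and the components of $w_*$ are monotone in $\ell$.

On such an interval, let $\Psi(\bp,\ell)$ be the sum of the components of $w_*$, with signs chosen to make each term nondecreasing in $\ell$. It is bounded. Differentiating $G(\bp,w_*)=\ell$ gives
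\begin{equation}\label{KL}
\psi\,\partial_\ell\Psi\ge1 .
\end{equation}
This is a version with parameters of the inequality in \cite{Kur}. It shows that $\int d\ell/\psi\le C$ over the interval. Since $\psi$ is monotone, we obtain
\begin{equation}\label{near}
\min_j|G-c_j|\le C|\nabla G|\qquad\text{on }S .
\end{equation}

\begin{lemma}\label{drift}
Let $c\in L_{\mathfrak t}$. Let $\Sigma$ be a definable set of pairs $(\bp,w)$, with compact fibers, on which $|G-c|\le C|\nabla G|+\omega$. When the orbit is in $\Sigma$,
\begin{equation}\label{A1}
\cE_c\le C|\nabla G|+\omega,\qquad |g'|\le\omega+o(|\nabla G|)\quad\text{for each bounded }g\in L_{\mathfrak t}.
\end{equation}
Let $H=\Phi(\bp,G)$ be bounded on $\Sigma$, where $\Phi$ is definable, $C^1$ and nondecreasing in its last argument. Then, when the orbit is in $\Sigma$,
\begin{equation}\label{A2}
H'\le-|\nabla H|\,\big(\tfrac12|\nabla G|-\omega\big)+\omega+o(|\nabla G|).
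\end{equation}
\end{lemma}

\begin{proof}
By \eqref{bdd}, $\eta\le\omega+o(\cE_c)$. This gives the first part of \eqref{A1}, and then \eqref{bdd} gives the second. So \eqref{H2} becomes $w'=-\nabla G+o(|\nabla G|)+O(\omega)$.

Choose a definable $w(\bp)$ which maximizes $|P_cH|/(1+|\nabla H|)$ on the fiber of $\Sigma$, where $P_c$ acts with $w$ fixed. At that point,
\[
P_cH=P_c[H(\bp,w(\bp))]-\langle\nabla H,P_cw\rangle .
\]
The germs $H(\bp,w(\bp))$ and $w(\bp)$ are bounded, so the maximum belongs to $I_c$. Thus $|P_cH|\le(1+|\nabla H|)\,\omega$ on $\Sigma$. The same argument for a spatial derivative gives $\varrho\,|\partial H|\le o(1)(1+|\nabla H|)$. Insert these bounds and \eqref{H3} in
\[
H'=\langle\nabla H,w'\rangle+P_cH+(\bp'-P_c)H .
\]
Since $\nabla H$ is a nonnegative multiple of $\nabla G$, we get \eqref{A2}.
\end{proof}

\subsection{Barriers and Length}

\begin{proof}[Proof of Lemma \ref{barrier}]
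Let $F$ be the set of finite limits of the germs $(c_j-c)/\gamma$. On $\Sigma=\{\vartheta\in J\}$, inequality \eqref{near} gives $|\nabla G|\ge\gamma/C$. So $|G-c|\le C|\nabla G|$ and $|\nabla\vartheta|\ge1/C$ there. As $\gamma\notin I_c$, every $\omega\in I_c$ is $o(\gamma)$, and hence $o(|\nabla G|)$. Now \eqref{A2} with $H=\vartheta$ gives $\vartheta'<0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{length}]
If $c_{j+1}-c_j\in I_{c_j}$, then \eqref{bdd} shows first that $c_{j+1}-c_j\in I_{c_{j+1}}$, and then that $I_{c_j}=I_{c_{j+1}}$. If $c_{j+1}-c_j\notin I_{c_j}$, the preceding proof shows that the level $G=\frac12(c_j+c_{j+1})$ is crossed only downwards. These levels cut the range of $G$ into at most $n_*$ bands. So the time interval splits into at most $n_*$ subintervals, each spent in one band.

Fix a band, and let $c$ be one of the $c_j$ in it. The others in it differ from $c$ by less than some $\omega_0\in I_c$. By \eqref{near}, $|G-c|\le C|\nabla G|+\omega_0$ on the band, so Lemma \ref{drift} applies. We construct a bounded function whose derivative is at most $-\cE_c/C$.

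On each of the two parts of the band where $|G-c|\ge\omega_0$, the value of $G$ lies in a single interval $(c_j,c_{j+1})$. There $H_1=\Psi(\bp,G)$ is bounded, and $|\nabla H_1|\ge1$ by \eqref{KL}. Let \eqref{A2} hold for $H_1$ on both parts with $\omega=\omega_1$. Choose $\omega_2\ge\omega_0$ in $I_c$ such that $|G-c|\ge\omega_2$ implies $|\nabla G|\ge16\,\omega_1$. Then
\[
H_1'\le-\tfrac13|\nabla G|\qquad\text{where }|G-c|\ge\omega_2 .
\]

On the part $|G-c|\le\omega_2$, the function $H_2=(G-c)/\omega_2$ is bounded. Let \eqref{A2} hold for it with $\omega=\omega_3\ge\omega_2$, and put $H_3=(\omega_2/\omega_3)H_2$. Using \eqref{A1} for the bounded germ $\omega_2/\omega_3$, we find
\[
H_3'\le-\frac{|\nabla G|^2}{2\omega_3}+|\nabla G|+\omega+o(|\nabla G|)\le-|\nabla G|+2\omega_3+\omega+o(|\nabla G|).
\]

On each nonempty outer part add to $H_1$ a bounded function of $\bp$, so that it agrees with $H_3$ on the level $G=c\pm\omega_2$. We obtain a bounded continuous function $H$ on the band, which is locally Lipschitz along the orbit. By \eqref{A1}, there is one $\omega\in I_c$ such that, almost everywhere,
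\[
H'\le-\tfrac14|\nabla G|+\omega,\qquad \cE_c\le C|\nabla G|+\omega .
\]
Choose a bounded $g$ with $P_cg\ge2\omega$. By \eqref{bdd},
\[
(H-g)'\le-\tfrac14|\nabla G|-\omega+o(\cE_c)\le-\cE_c/C .
\]
Since $H-g$ is bounded, $\int\cE_c\,d\tau\le C$ over the subinterval. Only finitely many statements near $\mathfrak t$ have been used, so they all hold on a single $D\in\mathfrak t$. The bound on $\int|w'|\,d\tau$ follows from \eqref{H2}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ACS} A. Albouy, H. Cabral and A. Santos. Some problems on the classical $n$-body problem. \emph{Celestial Mech. Dynam. Astronom.}, 113:369--375, 2012.
\bibitem{CMR} F. Cano, R. Moussu and J.-P. Rolin. Non-oscillating integral curves and valuations. \emph{J. Reine Angew. Math.}, 582:107--141, 2005.
\bibitem{Car} \'E. Cartan. Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien. \emph{Ann. Soc. Polon. Math.}, 6:1--7, 1927.
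\bibitem{Cha} J. Chazy. Sur certaines trajectoires du probl\`eme des $n$ corps. \emph{Bull. Astron.}, 35:321--389, 1918.
\bibitem{CH} B. Choi and P.-K. Hung. Thom's gradient conjecture for nonlinear evolution equations. arXiv:2405.17510.
\bibitem{DJK} T. Do, A. Jentzen and B. Kuckuck. On the gradient conjecture at infinity: finite spherical length for gradient trajectories of definable potentials. arXiv:2610.29211.
\bibitem{DM} L. van den Dries and C. Miller. Geometric categories and o-minimal structures. \emph{Duke Math. J.}, 84:497--540, 1996.
\bibitem{DS} L. van den Dries and P. Speissegger. O-minimal preparation theorems. In \emph{Model Theory and Applications}, Quad. Mat. 11, 87--116, 2002.
\bibitem{FT} D. Ferrario and S. Terracini. On the existence of collisionless equivariant minimizers for the classical $n$-body problem. \emph{Invent. Math.}, 155:305--362, 2004.
\bibitem{FS} P. Fortuny and F. Sanz. Gradient vector fields do not generate twister dynamics. \emph{J. Differential Equations}, 174:91--100, 2001.
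\bibitem{GSZ} A. Gierzkiewicz, R. Schaefer and P. Zgliczy\'nski. No infinite spin for partial collisions converging to isolated central configurations on the plane. arXiv:2408.16409.
\bibitem{GS} V. Grandjean and F. Sanz. On restricted analytic gradients on analytic isolated surface singularities. arXiv:1105.3888.
\bibitem{HJ} A. Haraux and M. A. Jendoubi. Convergence of solutions of second-order gradient-like systems with analytic nonlinearities. \emph{J. Differential Equations}, 144:313--320, 1998.
\bibitem{Kur} K. Kurdyka. On gradients of functions definable in o-minimal structures. \emph{Ann. Inst. Fourier}, 48:769--783, 1998.
\bibitem{KMP} K. Kurdyka, T. Mostowski and A. Parusi\'nski. Proof of the gradient conjecture of R. Thom. \emph{Ann. of Math.}, 152:763--792, 2000.
\bibitem{LR} J.-M. Lion and J.-P. Rolin. Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles. \emph{Ann. Inst. Fourier}, 47:859--884, 1997.
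\bibitem{MM} R. Moeckel and R. Montgomery. No infinite spin for planar total collision. \emph{J. Amer. Math. Soc.}, 38, 2025. arXiv:2302.00177.
\bibitem{Pal} J. Palmore. Measure of degenerate relative equilibria. I. \emph{Ann. of Math.}, 104:421--429, 1976.
\bibitem{Par} A. Parusi\'nski. Lipschitz stratification of subanalytic sets. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 27:661--696, 1994.
\bibitem{PZ} G. Pinzari and P. Zgliczy\'nski. No infinite spin for total collisions in the spatial $N$-body problem. arXiv:2604.22172.
\bibitem{San} F. Sanz. Non oscillating solutions of analytic gradient vector fields. \emph{Ann. Inst. Fourier}, 48:1045--1067, 1998.
\bibitem{Spe} H. Sperling. On the real singularities of the $N$-body problem. \emph{J. Reine Angew. Math.}, 245:15--40, 1970.
\bibitem{Sun} K. Sundman. M\'emoire sur le probl\`eme des trois corps. \emph{Acta Math.}, 36:105--179, 1912.
\bibitem{WY1} Z. Wang and G. Yu. The problem of infinite spin for parabolic and collision solutions in the planar $n$-body problem. arXiv:2507.05801.
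\bibitem{WY2} Z. Wang and G. Yu. No infinite spin in the $n$-body problem in all dimensions. arXiv:2609.33250.
\bibitem{Win} A. Wintner. \emph{The Analytical Foundations of Celestial Mechanics}. Princeton University Press, 1941.
\bibitem{Yu} X. Yu. On the problem of infinite spin in total collisions of the planar $N$-body problem. arXiv:1911.11006.
\bibitem{YZ} X. Yu and L. Zhao. Exclusion of infinite spin for $N$-body problem in $\R^d$. arXiv:2606.31196.
\end{thebibliography}

\end{document}
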